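\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[lined,algoruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\depth}{\mathit{depth}}
\newcommand{\low}{\mathit{low}}
\newcommand{\high}{\mathit{high}}
\newcommand{\key}{\mathit{key}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title{Incremental Low-High Orders and Dominators\\ in $n^{3-\Omega(1/\log\log n)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A low-high order of a flow graph is a preorder of its dominator tree that certifies the tree and yields two strongly divergent spanning trees. Georgiadis, Karanasiou, Konstantinos and Laura maintain such an order through $m$ edge insertions in an $n$-vertex graph in $O(mn)$ total time. This is cubic on dense graphs, and it is also the best previous bound for the dominator tree alone. We give a deterministic algorithm that maintains both the tree and the order in $O(\min\{mn,\,n^{3-\gamma/\log\log n}\})$ total time, for a constant $\gamma>0$, with constant query time. We also prove that the problem has a randomized algorithm with total time $O(n^{3-\varepsilon})$, for some constant $\varepsilon>0$, if and only if online Boolean matrix-vector multiplication has one. Only the hardness direction was known. The new bound carries over to strongly divergent spanning trees, disjoint path queries, and fault-tolerant reachability.
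\end{abstract}

\section{Introduction}

Let $G=(V,E,s)$ be a \emph{flow graph}, that is, a directed graph with a start vertex $s$. We call a vertex \emph{reachable} if $s$ has a path to it. For reachable $v$ and $w$, we say that $v$ \emph{dominates} $w$ if no path from $s$ to $w$ avoids $v$. Domination is the ancestor relation of a tree $D$ with root $s$, the \emph{dominator tree}. We write $d(v)$ for the parent of $v$ in $D$, and $D(v)$ for the set of its descendants, including $v$. The tree is a basic tool in compilers and in algorithms for directed connectivity. Lengauer and Tarjan~\cite{LT} compute it in almost linear time, and linear-time algorithms are known~\cite{BGKRTW}.

Georgiadis and Tarjan~\cite{GT} introduced low-high orders as a certificate for $D$. A preorder $\delta$ of $D$ is a \emph{low-high order} if every reachable $v\ne s$ has in-neighbors $\low(v)$ and $\high(v)$ such that
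\begin{equation}\label{eq:witness}
\low(v)=\high(v)=d(v),\qquad\text{or}\qquad \low(v)<_\delta v<_\delta \high(v)\ \text{ and }\ \high(v)\notin D(v).
\end{equation}
We refer to these in-neighbors as the \emph{witnesses} of $v$. Besides making $D$ easy to verify, they define two spanning trees $B$ and $R$ that are \emph{strongly divergent}: for any $v$ and $w$, one can go from $s$ to $v$ in one tree and from $s$ to $w$ in the other so that the two paths meet only in common dominators of $v$ and $w$.

We study the problem of maintaining $D$, $\delta$ and the witnesses while $m$ edges are inserted into an initially edgeless graph on $n$ vertices. The tree alone can be maintained in $O(mn)$ total time~\cite{AL,CFNP,GILS}. Georgiadis, Karanasiou, Konstantinos and Laura~\cite{GKKL} obtained the same bound for low-high orders. Later work treats edge deletions, for dominators in general graphs~\cite{GHIKP} and for low-high orders in acyclic graphs~\cite{GGIKL}, but does not improve the incremental bound.

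There is a known obstacle to a large improvement. In \emph{online matrix-vector multiplication} (OMv), we are given an $n\times n$ Boolean matrix and then $n$ vectors, and each Boolean product must be output before the next vector arrives. The OMv conjecture~\cite{HKNS} says that no randomized algorithm does this in \emph{truly subcubic} time, that is, in time $O(n^{3-\varepsilon})$ for a constant $\varepsilon>0$. Georgiadis, Hansen, Italiano, Krinninger and Parotsidis~\cite{GHIKP} showed that the conjecture rules out total time $O((mn)^{1-\varepsilon})$ for incremental dominators. On the other hand, Larsen and Williams~\cite{LW} solve OMv in randomized time $n^3/2^{\Omega(\sqrt{\log n})}$. No comparable saving was known for dominators.

Our first result (Theorem~\ref{thm:main}) is a deterministic algorithm for incremental low-high orders with total time
\[
O\bigl(\min\{mn,\ n^{3-\gamma/\log\log n}\}\bigr)
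\]
for a constant $\gamma>0$. On dense graphs it improves the bound of~\cite{GKKL} by a factor of $2^{\Omega(\log n/\log\log n)}$. The arrays $d$, $\low$ and $\high$ are stored explicitly. The position of a vertex in $\delta$, and whether one vertex dominates another, are returned in constant time.

Our second result (Theorem~\ref{thm:equiv}) is a converse of the lower bound of~\cite{GHIKP} for dense graphs: a truly subcubic algorithm for OMv gives a truly subcubic algorithm for incremental low-high orders. We do not obtain a truly subcubic bound unconditionally. By this equivalence, doing so is the same as refuting the OMv conjecture. We also note that our first result improves on $O(mn)$ only for $m>n^{2-\gamma/\log\log n}$, and that it uses superquadratic space.

The $O(mn)$ bound has two sources: $O(n)$ time per insertion to rebuild the order, and a search that can examine each edge $\Theta(n)$ times. In Section~\ref{sec:incremental} we remove the first cost by localizing the sparse-subgraph method of~\cite{GKKL}, and we reduce the search to a problem on the adjacency matrix. Section~\ref{sec:counting} solves that problem with exact matrix-vector products. Since~\cite{LW} gives only Boolean products, and a smaller saving, we construct the data structure for these products from scratch. Section~\ref{sec:omv} solves the same problem given only Boolean products. In Section~\ref{sec:applications} we obtain the following within the bound of our first result:
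\begin{itemize}
\item two strongly divergent spanning trees, with queries for maximally disjoint paths from $s$ and for paths from $s$ that avoid a given vertex;
\item $O(n)$-time queries for a smallest set of edges that completes a given spanning forest to a subgraph with the same dominators as $G$.
\end{itemize}

\section{Preliminaries}

We use a word RAM with $O(\log n)$-bit words and assume that $n$ is sufficiently large. Logarithms are binary, and $\tO$ hides factors polylogarithmic in $n$. Loops, repeated edges and edges into $s$ are ignored, so $m\le n^2$. We write $\depth(v)$ for the depth of $v$ in $D$. A prime denotes an object after an insertion, and $v$ is \emph{affected} if $d'(v)\ne d(v)$. An insertion never gives a reachable vertex a new dominator.

A tree on the reachable vertices, rooted at $s$, has the \emph{parent property} if for each edge $(u,v)$ with $u$ reachable, the parent of $v$ is an ancestor of $u$. We rely on two published results.

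\begin{lemma}[\cite{GT}]\label{lem:static}
The dominator tree has the parent property. Conversely, a tree with the parent property is the dominator tree if it has a preorder and witnesses that satisfy~\eqref{eq:witness} with respect to that tree. The dominator tree and a low-high order of any flow graph can be computed in linear time.
\end{lemma}

\begin{lemma}[\cite{GILS}]\label{lem:affected}
Let $x$ and $y$ be reachable, and let $z$ be their nearest common ancestor in $D$. Inserting $(x,y)$ affects $v$ if and only if $\depth(v)\ge\depth(z)+2$ and $G$ has a path from $y$ to $v$ whose vertices all have depth at least $\depth(v)$. In that case $d'(v)=z$.
\end{lemma}

Let $G_0$ be the subgraph formed by the \emph{witness edges} $(\low(v),v)$ and $(\high(v),v)$. Since $\low(v)<_\delta v$, it has the same reachable vertices as $G$, and by Lemma~\ref{lem:static} its dominator tree is $D$. Hence every graph between $G_0$ and $G$ has dominator tree $D$.

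If $w\in D(v)$, then $v$ has a path to $w$ inside $D(v)$. Indeed, take a simple path from $s$ to $w$. If a vertex after $v$ on this path were not dominated by $v$, then $w$ could be reached without passing through $v$.

\section{Incremental low-high order}\label{sec:incremental}

An edge with an unreachable tail is kept in a waiting list of its tail, and is not yet regarded as part of $G$. If $(x,y)$ is inserted with $x$ reachable and $y$ unreachable, then $y$ becomes a leaf of $D$ with parent $x$. We place $y$ directly after $x$ in $\delta$, set $\low(y)=\high(y)=x$, and then insert the waiting edges of $y$ one at a time. Thus every edge is processed at most once.

Suppose now that $x$ and $y$ are both reachable. If $x\in D(d(y))$, then $D$ keeps the parent property and nothing changes. Otherwise, let $z$ be the nearest common ancestor of $x$ and $y$, and let $c$ be the child of $z$ that is an ancestor of $y$. Then $y\in D(c)\setminus c$ and $x\notin D(c)$. The next two subsections treat this case.

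\subsection{Affected vertices}

Let $S$ be the set of vertices that $y$ can reach inside $D(c)\setminus c$. We find $S$ by a variant of the depth-based search of~\cite{GILS}. Initially only $y$ is found, and $\key(y)=\depth(y)$. In each step we \emph{scan} a found but unscanned vertex $u$ of largest key. Every out-neighbor $v\in D(c)\setminus c$ of $u$ that was not found before is now found, and gets $\key(v)=\min\{\key(u),\depth(v)\}$. The edges $(u,v)$ used in this way form a tree $F$ on $S$, and $\key(v)$ is the smallest depth on the path from $y$ to $v$ in $F$.

\begin{lemma}\label{lem:search}
The search has the following properties.
\begin{itemize}
\item[(a)] If $v\in S$ then $D(v)\subseteq S$.
\item[(b)] All affected vertices lie in $S$, and $G_0\cup F\cup\{(x,y)\}$ has dominator tree $D'$.
\item[(c)] If $v\in S$ then $d'(v)\in S\cup\{z\}$ and $\depth'(v)<\depth(v)$. All other vertices keep their parents and depths.
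\end{itemize}
\end{lemma}
\begin{proof}
Part (a) holds because $v$ reaches each of its descendants inside $D(v)\subseteq D(c)\setminus c$.

For (b), let $v$ be affected and let $\pi$ be the path given by Lemma~\ref{lem:affected}. By the parent property, an edge that leaves $D(c)$ ends at depth at most $\depth(z)+1$. This is also the depth of $c$. So $\pi$ stays inside $D(c)\setminus c$, and $v\in S$.

We claim that every vertex of $\pi$ has key at least $\depth(v)$. This is true for $y$. Suppose that it is true for $u$, and let $w\ne y$ follow $u$ on $\pi$. Vertex $w$ is found no later than during the scan of $u$. Vertices are scanned in nonincreasing order of key, so $\key(w)\ge\min\{\key(u),\depth(w)\}\ge\depth(v)$. This proves the claim.

In particular, the path from $y$ to $v$ in $F$ satisfies Lemma~\ref{lem:affected}. The graph $G_0\cup F\subseteq G$ has dominator tree $D$. By that lemma, inserting $(x,y)$ affects the same vertices in this graph as in $G$, and gives them the same new parent.

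For (c), let $v\in S$ and suppose that $d(v)\notin S$. Since $d(v)\in D(c)$ and $x\notin D(c)$, some path from $s$ to $x$ avoids $d(v)$. It extends through $(x,y)$ and $F$ to a path to $v$ that avoids $d(v)$, so $v$ is affected. Hence $d'(v)\in S\cup\{z\}$ in every case. It follows that $c$ no longer dominates $v$, so the depth of $v$ decreases. By (a) and (b), a vertex outside $S$ has no affected ancestor.
\end{proof}

\subsection{A local low-high order}

We define a flow graph $H$ with start vertex $z$ on the vertex set $S\cup\{z,c,x^*\}$, where $x^*$ is a new vertex. It has the edges $(z,c)$ and $(z,x^*)$, the edge $(x^*,y)$, the edges of $F$, and all witness edges that enter a vertex of $S$. If such a witness edge has its tail outside $S$, we replace the tail by $c$. By the parent property, the original tail lies in $D(c)\setminus S$.

Each edge of $H$ with head in $S$ thus \emph{represents} an edge of $G'$, where $(x^*,y)$ represents $(x,y)$. The graph $H$ has $O(|S|)$ edges.

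\begin{lemma}\label{lem:H}
In the dominator tree of $H$, the vertices $c$ and $x^*$ are leaves with parent $z$, and each $v\in S$ has parent $d'(v)$.
\end{lemma}
\begin{proof}
Let $v\in S$. A path from $s$ to $v$ in $G_0\cup F\cup\{(x,y)\}$ gives a path in $H$: keep the part after its last vertex outside $S$, and prefix it with $z,c$ or $z,x^*$. A path in $G_0$ gives one that avoids $x^*$. The path through $x^*$ and $F$ avoids $c$. So neither $c$ nor $x^*$ dominates $v$ in $H$.

Now let $w\in S$. If $w$ does not dominate $v$ in $G'$, then Lemma~\ref{lem:search}(b) and the same transformation give a path to $v$ in $H$ that avoids $w$. Conversely, take such a path in $H$. It enters $S$ once, by an edge that represents an edge with tail $u\notin S$. By Lemma~\ref{lem:search}(a), $s$ has a path to $u$ that avoids $w$. So $w$ does not dominate $v$ in $G'$.

Thus $v$ has the same dominators from $S$ in $H$ and in $G'$, and Lemma~\ref{lem:search}(c) completes the proof.
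\end{proof}

Let $\zeta$ be a low-high order of $H$. By~\eqref{eq:witness}, the first and the last child of $z$ in $\zeta$ must each have an edge from $z$. So these children are $c$ and $x^*$.

Reversing the order of the children of $z$, while keeping the order inside each of their subtrees, gives another low-high order. Indeed, a child of $z$ in $S$ has its witnesses in the subtrees of siblings on opposite sides of it, and they exchange roles. For a deeper vertex, all in-neighbors lie in the same subtree as the vertex itself. We may therefore assume that
\[
x^*<_\zeta c\quad\text{if and only if}\quad x<_\delta c .
\]

We obtain $\delta'$ by removing $S$ from $\delta$ and reinserting it as one block, ordered by $\zeta$. The block goes directly before $c$ if $x<_\delta c$, and directly after the last vertex of $D(c)\setminus S$ otherwise. For $v\in S$ we choose witness edges for $\zeta$ in $H$ and take the edges that they represent. All other vertices keep their witnesses.

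\begin{lemma}\label{lem:correct}
The order $\delta'$ is a low-high order of $G'$, with the stated witnesses.
\end{lemma}
\begin{proof}
The tree $D'$ results from $D$ by removing $S$ and attaching it below $z$ as in the dominator tree of $H$. Hence $\delta'$ is a preorder of $D'$.

Let $v\in S$. In $\delta'$, the vertex $x$ lies on the same side of the block $S$ as $x^*$ does in $\zeta$. This includes the case $x=z$. Likewise, $D(c)\setminus S$ lies on the same side as $c$. The descendants of $v$ are the same in the two trees, and an edge of $H$ from the parent of $v$ to $v$ has both ends in $S$. So the witnesses of $v$ in $H$ give witnesses in $G'$.

Let $v\notin S$. Then $d'(v)=d(v)$ and $D'(v)\subseteq D(v)$. It suffices to show that, in the second case of~\eqref{eq:witness}, each witness $u$ stays on the same side of $v$. This is clear if $u\notin S$, so let $u\in S$. Then $v\notin D(c)\setminus c$, for otherwise $v$ would belong to $S$. Also $v\ne c$, because the witnesses of $c$ lie outside $D(c)$. So $v\notin D(c)$. The set $D(c)$ occupies the same interval of positions in $\delta$ and $\delta'$, and therefore $u$ stays on the same side of $v$.
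\end{proof}

\subsection{Algorithm}

Since $D(c)\setminus c$ is an interval of $\delta$, the search needs only the following operation. For a vertex $u$ and an interval $I$ of the list $\delta$, $\mathsf{Extract}(u,I)$ returns the out-neighbors of $u$ in $I$ and removes them from the list. Algorithm \textsf{LocalInsert} summarizes the update.

\begin{algorithm}[t]
\DontPrintSemicolon
\KwIn{A new edge $(x,y)$ with $x$ and $y$ reachable.}
Add $(x,y)$ to $G$.\;
\lIf{$x\in D(d(y))$}{\KwRet}
Find $z$ and $c$, and record whether $x<_\delta c$.\;
Remove $y$ from $\delta$. Set $S\leftarrow\{y\}$, $F\leftarrow\emptyset$ and $\key(y)\leftarrow\depth(y)$.\;
\While{$S$ has an unscanned vertex}{
Choose such a vertex $u$ of largest key, and mark it scanned.\;
Let $I$ be the interval formed by the vertices of $D(c)\setminus c$ still in $\delta$.\;
\ForEach{$v\in\mathsf{Extract}(u,I)$}{
Add $v$ to $S$ and $(u,v)$ to $F$. Set $\key(v)\leftarrow\min\{\key(u),\depth(v)\}$.\;}}
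Build $H$, and compute its dominator tree and the order $\zeta$.\;
Update $d$, $\depth$, $\low$ and $\high$ on $S$, and reinsert $S$ into $\delta$.\;
\caption{$\mathsf{LocalInsert}(x,y)$}
\end{algorithm}

\begin{lemma}\label{lem:overhead}
Over all insertions there are $O(n^2)$ calls to $\mathsf{Extract}$, and $O(n^2)$ removals from and insertions into $\delta$. The work outside $\mathsf{Extract}$ takes $O(n^{5/2})$ time. Position and domination queries take constant time.
\end{lemma}
\begin{proof}
A vertex has depth less than $n$ when it becomes reachable. Its depth never increases, and it decreases whenever the vertex belongs to $S$. So the sizes of all the sets $S$ sum to at most $n^2$, which gives the first claim.

We store $\delta$ in $O(\sqrt n)$ chunks of $O(\sqrt n)$ consecutive elements. An element knows its chunk and its offset, and a chunk knows its starting position. A position query then takes constant time, and inserting or removing an element takes $O(\sqrt n)$ amortized time. We store in the same way the sequence of opening and closing brackets of the corresponding traversal of $D$. This gives ancestor tests and subtree sizes in constant time, and an update moves $2|S|$ brackets.

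We also keep $\delta$ in a balanced search tree that records the smallest depth in each of its subtrees. The ancestor of $y$ at depth $i$ is the last vertex of depth at most $i$ that does not come after $y$, so it is found in $O(\log n)$ time. Binary search on $i$ gives $z$ and $c$. The priority queue costs $O(|S|\log n)$, and the work on $H$ is $O(|S|)$ by Lemma~\ref{lem:static}. So an insertion costs $O((|S|+1)\sqrt n)$ amortized time outside $\mathsf{Extract}$.
\end{proof}

\subsection{Extracting neighbors}

We reduce $\mathsf{Extract}$ to a problem that involves no order. An \emph{extraction structure} stores an $n\times n$ zero-one matrix $M$, initially zero, whose entries can be set to one. Let $N(u)$ be the set of columns in which row $u$ has a one; we call them the neighbors of $u$. A \emph{session} starts with a set $U$ of columns and serves the following operations online:
\begin{itemize}
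\item $\mathsf{Drop}(w)$ deletes a column $w\in U$ from $U$;
\item $\mathsf{Take}(u)$ returns $N(u)\cap U$ and deletes these columns from $U$.
\end{itemize}
A session has at most $n$ calls to $\mathsf{Take}$. Several sessions may be open at once, and $M$ does not change while a session is open. The structure has \emph{saving} $\tau$ if, in amortized time, initialization costs $O(n^{5/2})$, setting an entry costs $O(\sqrt n)$, and a whole session costs $O(n^2/\tau)$.

\begin{lemma}\label{lem:reduction}
Given an extraction structure with saving $\tau$, where $1\le\tau\le\sqrt n$, we can maintain $D$, $\delta$ and the witnesses through any sequence of insertions in $O(n^3/\tau^{1/3})$ total time.
\end{lemma}
\begin{proof}
Let $\ell=\lceil\tau^{1/3}\rceil$. An \emph{event} is an edge insertion, a call to $\mathsf{Extract}$, or the removal or insertion of one vertex in $\delta$. There are $O(n^2)$ events. We end a \emph{phase} as soon as it contains at least $n/\ell$ events and no call to $\mathsf{Extract}$ is in progress. So there are $O(n\ell)$ phases.

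At the start of a phase we update $M$ to the adjacency matrix of $G$. We cut $\delta$ into at most $\ell$ intervals of at most $\lceil n/\ell\rceil$ vertices, and open a session for each of them. A vertex becomes \emph{dirty} for the rest of the phase when it is removed from $\delta$, inserted into $\delta$, or is the head of a new edge. It is then dropped from its session, if it still belongs to one. So the sets $U_1,U_2,\ldots$ of the sessions partition the clean vertices of $\delta$. Clean vertices keep their relative order, and their columns in $M$ are up to date.

To execute $\mathsf{Extract}(u,I)$, we first test the $O(n/\ell)$ dirty vertices one by one, using their positions and a separate, current adjacency matrix. Each $U_i$ is kept as a linked list in the order $\delta$, so its first and last elements show how it lies relative to $I$. At most two sets straddle an end of $I$, and we test their elements one by one as well. For each set $U_i\subseteq I$ we call $\mathsf{Take}(u)$ in its session. Finally, we remove all the reported vertices from $\delta$.

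Outside the sessions, an event costs $O(n/\ell+\ell+\sqrt n)=O(n/\ell)$ amortized time. There are $O(n\ell^2)$ sessions, and they cost $O(n^3\ell^2/\tau)$ in total. Both contributions are $O(n^3/\tau^{1/3})$.
\end{proof}

\section{A deterministic extraction structure}\label{sec:counting}

We now count, for a given set of columns, the neighbors that each row has in the set. We cut $M$ into blocks with $2^k$ columns and show that the product of a block with a zero-one vector is determined by few values, per row, of polynomials in only $k+1$ variables. Over a small field such polynomials can be tabulated.

The use of tables follows the Four Russians method~\cite{ADKF} and its online version~\cite{Williams}, and tabulating a polynomial over a small field is an idea of Kedlaya and Umans~\cite{KU}. Computing several products at once for less than their separate costs goes back to Sch\"onhage~\cite{Schoenhage} and, in group algebras, to Cohn, Kleinberg, Szegedy and Umans~\cite{CKSU}. Two devices below are adapted from the proof that the matrix multiplication exponent is at most $9/4$~\cite{OpenAI}: placing a convolution next to its transpose, and using auxiliary variables to discard terms with a wrong label. We combine them with the Frobenius map and the elementary symmetric polynomials.

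\subsection{A polynomial identity}

Let $k\ge2$, let $p\ge k^2$ be a prime, and let $\F$ be the field with $p^2$ elements. We use multi-index notation, and $\mathbf 1$ denotes the all-ones vector.

Let $e_0=1,e_1,\ldots,e_k$ be the elementary symmetric polynomials in $t=(t_1,\ldots,t_k)$. It is classical that $e_1,\ldots,e_k$ are algebraically independent, and that the $k!$ monomials $t^\alpha$ with $0\le\alpha_i<i$ form a basis of $\F[t]$ as a module over $\F[e_1,\ldots,e_k]$~\cite{Artin}. Let $\mathcal B$ be the set of pairs $(\alpha,\beta)$ in which $\alpha$ is such an exponent and $\beta=(\beta_0,\ldots,\beta_k)$ is a vector of nonnegative integers with sum $p$. Then
\[
|\mathcal B|=k!\binom{p+k}{k}\ge(p+1)^k .
\]
The polynomials $t^\alpha e(t)^\beta$, for $(\alpha,\beta)\in\mathcal B$, are linearly independent and have degree less than $p+k$ in each variable. So there are dual polynomials $\Lambda_{\alpha,\beta}$, with the same degree bound, such that
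\begin{equation}\label{eq:dual}
\text{the constant term of }\ \Lambda_{\alpha,\beta}(t^{-1})\,t^{\alpha'}e(t)^{\beta'}\ \text{ is }
\begin{cases}1&\text{if }(\alpha,\beta)=(\alpha',\beta'),\\0&\text{otherwise.}\end{cases}
\end{equation}

A \emph{label} is a $k$-element subset $g$ of $\{1,\ldots,2k\}$. We identify it with its indicator vector and write $\bar g$ for its complement. We use variables $X=(X_1,\ldots,X_{2k})$, $Y=(Y_1,\ldots,Y_{2k})$ and $Z$. By $X_g$ we mean the $k$-tuple of the variables $X_f$ with $f\in g$, in increasing order of $f$.

The columns of a block are indexed by $j\in\{0,1\}^k$. Its rows are indexed by the tuples $r=(g,\sigma,\alpha,\beta,w)$ in which $g$ is a label,
\[
\sigma\in\{0,\ldots,p-k-1\}^k,\qquad(\alpha,\beta)\in\mathcal B,\qquad w\in\{0,\ldots,p^2-p-2\}^{2k}.
\]
Let $L$ be the number of rows. We define the Laurent polynomials
\begin{align*}
\Phi_{r,j}&=X_g^{\,\sigma-pj}\;X_{\bar g}^{\,(p-k)\mathbf 1+\alpha}\;Y^{\,w-pg}\;Z^{\langle g,w\rangle},\\
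\Psi_r&=X_g^{-\sigma}\;X_{\bar g}^{-(p-k)\mathbf 1}\,\Lambda_{\alpha,\beta}(X_{\bar g}^{-1})\;Y^{-w}\;Z^{-\langle g,w\rangle}.
\end{align*}
For a zero-one vector $b=(b_j)$ indexed by the columns, let $b(t)=\sum_jb_jt^j$, and define $h=(h_0,\ldots,h_k)$ by
\[
h_i=\sum_{\text{labels }g}Y^{g}\;b(X_g)\;e_i(X_{\bar g}).
\]

Since $p$ is odd, $2p+2$ divides $p^2-1$. Let $\mu$ be the subgroup of $\F^*$ of order $2p+2$. We evaluate $(X,Y,Z)$ at the points of
\[
\Omega=\mu^{2k}\times(\F^*)^{2k}\times\F^* .
\]
The number $|\Omega|$ is coprime to $p$, so averages over $\Omega$ are defined in $\F$.

\begin{lemma}\label{lem:identity}
For all rows $r=(g,\sigma,\alpha,\beta,w)$ and $r'=(g',\sigma',\alpha',\beta',w')$ and every column $j$, the average of $\Psi_r\,\Phi_{r',j}\,h^{\beta'}$ over $\Omega$ is $b_j$ if $r=r'$, and is $0$ otherwise.
\end{lemma}
\begin{proof}
Say that a monomial \emph{survives} if its $X$-exponents are divisible by $2p+2$ and its $Y$- and $Z$-exponents are divisible by $p^2-1$. A surviving monomial has average $1$, and any other monomial has average $0$. The polynomial $h^{\beta'}$ is a product of $p$ factors, each of degree at most one in every $X_f$ and $Y_f$. So all its exponents lie in $[0,p]$.

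Suppose that $g\ne g'$. Labels have equal size, so there is an $f\in g\setminus g'$. The exponent of $X_f$ lies in $[-(p-k-1),0]$ in $\Psi_r$, and in $[p-k,p-1]$ in $\Phi_{r',j}$. In the whole product it therefore lies in $[1,2p-1]$, and nothing survives.

Suppose now that $g=g'$. Up to a summand in $[0,p]$ that comes from $h^{\beta'}$, the exponents in the product are as follows.
\begin{itemize}
\item For $f\in g$, the exponent of $X_f$ is a coordinate of $\sigma'-\sigma-pj$.
\item For $f\notin g$, the exponent of $X_f$ lies in $[-(p+k-1),k-1]$.
\item The exponent of $Y_f$ is $w'_f-w_f-pg_f$.
\end{itemize}
Including that summand, all $X$-exponents have absolute value less than $2p$, and all $Y$-exponents have absolute value at most $p^2-2$. So in a surviving monomial all these exponents are zero.

Expand $h^{\beta'}$ by choosing labels $g^{(1)},\ldots,g^{(p)}$ in its $p$ factors. The $Y$-exponents vanish exactly when $w'-w=\sum_{i=1}^p(g-g^{(i)})$. The exponent of $Z$ is then
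\[
\langle g,w'-w\rangle=\sum_{i=1}^p\bigl(k-|g\cap g^{(i)}|\bigr).
\]
This lies in $[0,pk]$, and $pk<p^2-1$. So survival forces $g^{(i)}=g$ for all $i$, and hence $w=w'$.

This choice of labels contributes $Y^{pg}\,b(X_g)^p\,e(X_{\bar g})^{\beta'}$ to $h^{\beta'}$. In characteristic $p$ we have $b(t)^p=\sum_{j'}b_{j'}t^{pj'}$. Thus, for $w=w'$, the average is the constant term of
\[
\Bigl(\sum_{j'}b_{j'}\,X_g^{\,\sigma'-\sigma+p(j'-j)}\Bigr)\cdot\Bigl(\Lambda_{\alpha,\beta}(X_{\bar g}^{-1})\,X_{\bar g}^{\alpha'}\,e(X_{\bar g})^{\beta'}\Bigr).
\]
The two factors have disjoint variables. The coordinates of $\sigma'-\sigma$ have absolute value less than $p$, so the first factor has constant term $b_j$ if $\sigma=\sigma'$, and $0$ otherwise. The constant term of the second factor is given by~\eqref{eq:dual}.
\end{proof}

\begin{lemma}\label{lem:count}
We have $|\Omega|=O(kp^2L)$.
\end{lemma}
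\begin{proof}
By definition, $|\Omega|=4^k(p+1)^{2k}(p^2-1)^{2k+1}$ and $L\ge\binom{2k}{k}(p-k)^k(p+1)^k(p^2-p-1)^{2k}$. Using $\binom{2k}{k}\ge4^k/(2k+1)$ and $(p^2-1)/(p^2-p-1)\le1+2/p$, we get
\[
\frac{|\Omega|}{L}\le(2k+1)\,p^2\Bigl(1+\frac{k+1}{p-k}\Bigr)^{k}\Bigl(1+\frac2p\Bigr)^{2k}.
\]
Since $p\ge k^2$ and $k\ge2$, the last two factors are at most $\exp(3)$ and $\exp(2)$.
\end{proof}

\subsection{Counting neighbors}

\begin{lemma}\label{lem:product}
There are a constant $\gamma_1>0$ and a deterministic data structure for an $n\times n$ zero-one matrix $M$, initially zero, with the following bounds. Initialization takes $O(n^{5/2})$ time, and setting an entry takes $O(\sqrt n)$ time. For any zero-one vector $b$, the integer product $Mb$ is computed in $O(n^{2-\gamma_1/\log\log n})$ time.
\end{lemma}
\begin{proof}
Let $\lambda=\lceil\log n\rceil$. By the prime number theorem we can choose $\lambda$ primes in $(\lambda^2,2\lambda^2]$. Their product exceeds $n$. So it suffices to compute $Mb$ modulo each of them, and then to apply Chinese remaindering in $\tO(n)$ time.

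Fix such a prime $p$, and let $k=\lfloor\gamma_0\lambda/\log\lambda\rfloor$ for a small constant $\gamma_0>0$. Then $p\ge k^2$. The numbers $L$, $|\Omega|$ and $|\F|^{k+1}$ are $p^{O(k)}$. The polynomials $\Lambda_{\alpha,\beta}$ are found by Gaussian elimination, and all $\Phi_{r,j}$ and $\Psi_r$ are evaluated on $\Omega$, in $p^{O(k)}$ time. We choose $\gamma_0$ so that every bound of the form $p^{O(k)}$ in this proof is at most $n^{1/4}$.

Pad $M$ with zeros and cut it into blocks with $L$ rows and $2^k$ columns. For a block $A$ and a point $\omega\in\Omega$, define
\[
P_{A,\omega}(q)=\sum_{r'=(g',\sigma',\alpha',\beta',w')}\ \sum_j A_{r',j}\,\Phi_{r',j}(\omega)\,q^{\beta'}\qquad(q\in\F^{k+1}).
\]
We store $P_{A,\omega}(q)$ for all $A$, $\omega$ and $q$. The tables have $O(n^{9/4})$ entries, all initially zero. Setting an entry of $M$ changes the tables of one block, at a cost of $p^{O(k)}$.

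Let $b^{(1)},b^{(2)},\ldots$ be the pieces of length $2^k$ of the query vector, and let $h^{(1)},h^{(2)},\ldots$ be the corresponding tuples of polynomials. For each $i$ and $\omega$ we compute $h^{(i)}(\omega)\in\F^{k+1}$, and pack it with $\omega$ into one word that serves as a table index. This takes $O(n^{5/4})$ time. Let $A^{(1)},A^{(2)},\ldots$ be the blocks in one band of $L$ rows. By Lemma~\ref{lem:identity}, for each row $r$ of the band we have, in $\F$,
\[
\sum_i\bigl(A^{(i)}b^{(i)}\bigr)_r=\frac1{|\Omega|}\sum_{\omega\in\Omega}\Psi_r(\omega)\sum_iP_{A^{(i)},\omega}\bigl(h^{(i)}(\omega)\bigr).
\]
The inner sum on the right does not depend on $r$. Computing it for all bands and all $\omega$ takes $O((n/L)\,|\Omega|\,(n/2^k))$ lookups and additions, which is $O(n^2kp^2/2^k)$ by Lemma~\ref{lem:count}. The outer sums take $O(n|\Omega|)=O(n^{5/4})$ time.

Over all the primes, a product therefore costs $\tO(n^2/2^k+n^{5/4})$. Since $2^k=n^{\Theta(1/\log\log n)}$, the lemma follows.
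\end{proof}

\begin{lemma}\label{lem:det}
There is a deterministic extraction structure with saving $n^{\Omega(1/\log\log n)}$.
\end{lemma}
\begin{proof}
Let $\tau=\lceil n^{\gamma_1/(3\log\log n)}\rceil$, so that Lemma~\ref{lem:product} computes a product in $O(n^2/\tau^3)$ time. Split the columns into $\tau$ parts of size $O(n/\tau)$. A \emph{refresh} uses $\tau$ products to count, for each row and each part, the neighbors of the row in that part that belong to $U$. We refresh at the start of a session, and after each operation that brings the number of deletions since the last refresh to $n/\tau$ or more. There are at most $\tau+1$ refreshes, which cost $O(n^2/\tau)$ in total.

For $\mathsf{Take}(u)$, we copy the $\tau$ counts of row $u$ and correct them by inspecting the columns deleted since the last refresh. This takes $O(\tau+n/\tau)=O(n/\tau)$ time. We then scan each part whose corrected count is positive. A scan costs $O(n/\tau)$ and deletes at least one column. So the session takes $O(n^2/\tau)$ time.
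\end{proof}

\begin{theorem}\label{thm:main}
There are a constant $\gamma>0$ and a deterministic algorithm that maintains the dominator tree, a low-high order and its witnesses through $m\ge1$ edge insertions into an initially edgeless flow graph with $n$ vertices, in
\[
O\bigl(\min\{mn,\ n^{3-\gamma/\log\log n}\}\bigr)
\]
total time. Parent, witness, position and domination queries take constant time.
\end{theorem}
\begin{proof}
Correctness follows from Lemmas~\ref{lem:H} and~\ref{lem:correct}. Lemmas~\ref{lem:overhead}, \ref{lem:reduction} and~\ref{lem:det} give the query times and total time $O(n^{3-\gamma/\log\log n})$. To obtain the minimum without knowing $m$, run the $O(mn)$ algorithm of~\cite{GKKL} for the first $n^{2-\gamma/\log\log n}$ insertions. If more edges arrive, start the new algorithm and give it all the edges inserted so far.
\end{proof}

\section{Equivalence with online matrix-vector multiplication}\label{sec:omv}

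The proof of Lemma~\ref{lem:det} subtracts deleted columns from a count. A Boolean product does not allow this: a row may appear to have neighbors in $U$ although all of them have just been deleted. We get around this by observing that rows which lose all their neighbors within a short time have those neighbors in a small common set. Most of the corresponding edges can be located in advance by sampling.

Assume that OMv can be solved in total time $O(n^{3-\varepsilon})$, where $0<\varepsilon\le1$, with success probability at least $2/3$. Let
\[
\tau=n^{\eta},\qquad K=\tau^{6/\varepsilon},\qquad K'=(\tau K)^{2/\varepsilon},
\]
where the constant $\eta>0$ is small enough that $K'\le n^{1/5}$.

\subsection{Sparse rows and popular columns}

\begin{lemma}\label{lem:list}
Let $\kappa\in\{K/4,K'\}$. With $O(n^{5/2})$ initialization time and $O(\sqrt n)$ time per change of $M$, we can support the following operation $\mathsf{List}(W,\kappa)$ in $\tO(n^2/\kappa^{\varepsilon/2})$ amortized time: given a set $W$ of columns, return $N(u)\cap W$ for every row $u$ with $|N(u)\cap W|\le n/\kappa$. Any polynomial number of calls are all correct with high probability.
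\end{lemma}
\begin{proof}
Let $\rho=\lceil\sqrt\kappa\rceil$, and cut $M$ into $\rho\times\rho$ blocks. On each block we run $O(\log n)$ independent copies of the OMv algorithm and take majority answers. We restart the copies when the block changes or when they have received $\rho$ vectors. This costs $\tO(\rho^{2-\varepsilon})$ per block and vector, plus $\tO(\rho^3)$ per block initially and per change. As $\rho=O(n^{1/10})$, the latter costs are within the stated bounds.

The vectors may depend on earlier answers. This is harmless because correct answers are unique. In an execution that is given the correct answers, the inputs of a copy are independent of its coins, and the real execution agrees with this one until the first wrong majority. So a union bound applies.

For $\mathsf{List}(W,\kappa)$, multiply each block by its piece of the indicator vector of $W$, in $\tO(n^2/\rho^\varepsilon)$ total time. This tells us, for every row, which groups of $\rho$ columns contain a neighbor in $W$. If a row has at most $n/\kappa$ such groups, we scan them. The scans take $O(n^2\rho/\kappa)$ time.
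\end{proof}

We also use sampling. For any set of columns, $\tO(K'^2)$ random columns estimate the number of neighbors that each row has in the set, with additive error at most $n/(2K')$. Similarly, for sets of rows $Q'\subseteq Q$, a sample of $\tO(K'^2)$ rows of $Q$ estimates the number of neighbors that each column has in $Q'$, with error at most $|Q|/(2K')$. Each estimation takes $\tO(nK'^2)$ time and uses fresh samples. By Hoeffding's inequality, all the estimates are within these bounds with high probability, and we assume that they are.

\begin{lemma}\label{lem:mask}
Given a nonempty set $Q$ of rows and a set $U$ of columns, we can compute in $\tO(nK'^2)$ time a set $C\subseteq U$ of $\tO(n/\tau)$ columns with the following property. For every set $W$ of at most $n/\tau^2$ columns, only $\tO(|Q|/\tau)$ rows $u\in Q$ satisfy both
\[
N(u)\cap U\subseteq W\qquad\text{and}\qquad|N(u)\cap(U\setminus C)|>n/K' .
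\]
\end{lemma}
\begin{proof}
Start with $C=\emptyset$, and call $|N(u)\cap(U\setminus C)|$ the \emph{residual degree} of $u$. We perform one round for each $\Delta=n,n/2,n/4,\ldots$ with $\Delta\ge n/K'$. Let $\theta=\tau\Delta|Q|/n$. Using the row estimates, we select a set $Q'\subseteq Q$ that contains all rows of $Q$ of residual degree at most $\Delta$, and none of residual degree above $2\Delta$. Using the column estimates, we add to $C$ all columns of $U\setminus C$ with at least $2\theta$ neighbors in $Q'$, and none with fewer than $\theta$. The errors are at most $\Delta/2$ and $\theta/2$, so both steps are possible. The round adds at most $2\Delta|Q|/\theta=2n/\tau$ columns.

Fix $W$, and consider the rows $u\in Q$ with $N(u)\cap U\subseteq W$. Say that such a row \emph{fails} in a round if its residual degree is at most $\Delta$ before the round and more than $\Delta/2$ after it. A failing row belongs to $Q'$ and has more than $\Delta/2$ neighbors in $(W\cap U)\setminus C$. Each of these columns has fewer than $2\theta$ neighbors in $Q'$. So at most $4\theta|W|/\Delta\le4|Q|/\tau$ rows fail in the round. A row that never fails ends with residual degree less than $n/K'$, and there are $O(\log n)$ rounds.
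\end{proof}

\subsection{Algorithm}

\begin{lemma}\label{lem:boolean}
Under the assumption of this section, there is a randomized extraction structure that serves a session in $\tO(n^2/\tau)$ amortized time, with high probability.
\end{lemma}
\begin{proof}
A row $u$ is \emph{resolved} once we know a set of $\tO(n/\tau)$ columns that contains $N(u)\cap U$. It stays resolved because $U$ only shrinks. If $u$ is resolved, $\mathsf{Take}(u)$ scans this set. Otherwise the call is \emph{slow} and scans all $n$ columns. After the call, $u$ is resolved with the empty set.

We divide the session in two separate ways. A \emph{period} ends with the operation that brings its number of deleted columns to $n/\tau^2$ or more. An \emph{epoch} is defined in the same way with $n/K$. There are at most $\tau^2+1$ periods and $K+1$ epochs.
\begin{itemize}
\item At the start of a period we call $\mathsf{List}(U,K/4)$. This resolves all rows with at most $4n/K$ neighbors in $U$.
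\item At the start of an epoch we estimate $|N(u)\cap U|$ for all rows. A row \emph{arrives} the first time that its estimate is at most $3n/K$. If the set $Q$ of arriving rows is nonempty, we compute the set $C$ of Lemma~\ref{lem:mask} and call $\mathsf{List}(U\setminus C,K')$. Each row that receives a list is resolved by this list together with a pointer to $C$.
\end{itemize}
The calls to $\mathsf{List}$ cost $\tO(\tau^2n^2/K^{\varepsilon/2}+Kn^2/K'^{\varepsilon/2})=\tO(n^2/\tau)$. Sampling costs $\tO(nKK'^2)=\tO(n^{8/5})$, which is smaller. The calls to $\mathsf{Take}$ that are not slow cost $\tO(n^2/\tau)$. It remains to show that there are $\tO(n/\tau)$ slow calls.

Consider a slow call $\mathsf{Take}(u)$. If $u$ has not arrived, it had more than $2n/K$ neighbors in $U$ at the start of the epoch. The call then deletes more than $n/K$ columns, so there are at most $K$ such calls. If $u$ has arrived, it had at most $4n/K$ neighbors in $U$ at that moment. So it arrived during the current period, since otherwise it would be resolved.

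At most $\tau^2+1$ calls are the last operation of their period. To count the others, fix a set $Q$ of rows that arrive together, and let $U_Q$ be the set $U$ at that moment. Let $W$ be the set of columns deleted in that period before its last operation, so $|W|<n/\tau^2$. If one of the remaining slow calls is $\mathsf{Take}(u)$ with $u\in Q$, then all of $N(u)\cap U_Q$ has been deleted by the end of this call. Hence $N(u)\cap U_Q\subseteq W$. Moreover, $u$ has more than $n/K'$ neighbors in $U_Q\setminus C$, because it was not resolved on arrival. By Lemma~\ref{lem:mask} there are $\tO(|Q|/\tau)$ such rows. The sets $Q$ are disjoint, and each row has at most one slow call. The total number of slow calls is thus $\tO(K+\tau^2+n/\tau)=\tO(n/\tau)$.
\end{proof}

\begin{theorem}\label{thm:equiv}
If one of the following problems has a bounded-error randomized algorithm with truly subcubic total time, then all three do:
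\begin{itemize}
\item[(i)] OMv;
\item[(ii)] maintaining the dominator tree, a low-high order and its witnesses under edge insertions, with the queries of Theorem~\ref{thm:main};
\item[(iii)] maintaining the parent array of the dominator tree under edge insertions.
\end{itemize}
\end{theorem}
\begin{proof}
An algorithm for (i) gives one for (ii) with total time $\tO(n^{3-\eta/3})$, by Lemmas~\ref{lem:reduction} and~\ref{lem:boolean}. An algorithm for (ii) also solves (iii).

That an algorithm for (iii) gives one for (i) is due to~\cite{GHIKP}; we include a short proof. Given a matrix $M$, take a path $s=x_0,x_1,\ldots,x_n$ and vertices $a_1,\ldots,a_n,r_1,\ldots,r_n$, each with an edge from $x_n$. Insert $(a_j,r_i)$ whenever $M_{ij}=1$. When the $t$-th vector $b$ arrives, insert $(x_{n-t},a_j)$ for every $j$ with $b_j=1$. Now $x_{n-t}$ dominates every $r_i$. If $(Mb)_i=1$, there are two internally disjoint paths from $x_{n-t}$ to $r_i$. If $(Mb)_i=0$, then $x_{n-t+1}$ still dominates $r_i$. So $(Mb)_i=1$ if and only if $d(r_i)=x_{n-t}$. The graph has $3n+1$ vertices.
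\end{proof}

\section{Applications of incremental low-high orders}\label{sec:applications}

The two applications below were obtained in $O(mn)$ total time in~\cite{GKKL}. Their query procedures read only information that Theorem~\ref{thm:main} provides in constant time. Their total update time therefore becomes $O(\min\{mn,\,n^{3-\gamma/\log\log n}\})$, deterministically.

\subsection{Strongly divergent spanning trees and path queries}

The graph $G_0$ has dominator tree $D$ and low-high order $\delta$. Applied to $G_0$, the construction of strongly divergent spanning trees in~\cite{GT} makes $\low(v)$ the parent of $v$ in $B$ and $\high(v)$ its parent in $R$. So both trees are maintained explicitly.

If $v<_\delta w$, the path to $v$ in $B$ and the path to $w$ in $R$ meet only in common dominators of $v$ and $w$~\cite{GT}. One comparison thus selects two maximally disjoint paths, which can be listed in time proportional to their length. If $w$ does not dominate $v$, the path to $v$ selected for the pair $v,w$ avoids $w$.

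\subsection{Fault-tolerant reachability}

Given a spanning tree of $G$, or a subforest of one, we want a smallest set of additional edges that yields a subgraph with the same dominators as $G$~\cite{BCR}. The procedure of~\cite[Section~4.2]{GKKL} decides which edges into $v$ to add from the witnesses of $v$, one comparison in $\delta$, and a test of whether $(d(v),v)\in E$. With the adjacency matrix, each of these takes constant time. A query is therefore answered in $O(n)$ time.

\end{document}
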